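# Asymmetric A Priori TSP: a polynomial-time $O(\log^{1+\varepsilon} n)$-approximation, superconstant hardness, and the adaptivity gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christalla, Puhlmann and Traub gave a randomized $O(\log^8 n)$-approximation for Asymmetric A Priori TSP in quasi-polynomial time. They asked whether a polylogarithmic ratio is possible in polynomial time, where the best known ratio was $O(\sqrt n)$. We give a deterministic polynomial-time $O(\log^{1+\varepsilon}n)$-approximation for every fixed $\varepsilon>0$. We also show that no constant ratio is possible unless P = NP, and that the adaptivity gap is $n^{1/3}$ up to logarithmic factors.

## 1. Introduction

An instance of Asymmetric A Priori TSP consists of a set $V$ of $n$ vertices, nonnegative directed costs $c$ satisfying the triangle inequality, and probabilities $p(v)$. A random *active set* $A$ contains each $v$ independently with probability $p(v)$. We seek a tour $T$, that is, a cyclic order of $V$, minimizing $\mathbb E\,c(T[A])$. Here $T[A]$ is $T$ shortcut to $A$. The *adaptivity gap* is the worst ratio between this optimum and $\mathbb E\,\mathrm{TSP}(A)$ over $n$-vertex instances.

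Constant-factor approximations are known for symmetric costs [ST, GGLS, BNPV] and for ordinary asymmetric TSP [STV, V]. For the general problem, the best previous results I know of are those of Christalla, Puhlmann and Traub [CPT]:

- an $O(\sqrt n)$-approximation in polynomial time;
- a randomized $O(\log^8 n)$-approximation in time $n^{O(\log n)}$;
- bounds of $\Omega(n^{1/4}/\log n)$ and $O(\sqrt n)$ on the adaptivity gap.

The first open question in [CPT] is whether a polylogarithmic ratio can be achieved in polynomial time. Our main theorem answers it.

**Theorem 1.** For every fixed $\varepsilon>0$, Asymmetric A Priori TSP has a deterministic polynomial-time $O(\log^{1+\varepsilon}n)$-approximation algorithm.

The degree of the polynomial is $2^{O(1/\varepsilon)}$. Unlike in the symmetric case and in ordinary asymmetric TSP, some dependence on $n$ in the ratio is necessary.

**Theorem 2.** Unless P = NP, Asymmetric A Priori TSP has no polynomial-time constant-factor approximation, even with costs in $\{0,1\}$.

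We also determine the exponent of the adaptivity gap.

**Theorem 3.** The adaptivity gap is $\Omega((n/\log n)^{1/3})$ and $O((n\log n)^{1/3})$.

**The main idea.** As in [CPT], we bound costs by routing through a hierarchy of pivot vertices. Their dynamic program remembers logarithmically many arbitrary pivots, so a state takes about $\log^2 n$ bits.

We use approximate pivots instead. If a $2^{-j}$ fraction of the current candidate vertices are acceptable pivots, one of them can be named with about $j$ bits. At a suitably chosen scale, these pivots also shrink the candidate set by a factor $2^{\Omega(j)}$ on average. The description lengths therefore telescope to $O(\log n)$ bits. The choice of scale is in the spirit of Seymour's region growing [Se].

## 2. Preliminaries

We write $\log$ for $\log_2$ and assume $c(v,v)=0$ and $n\ge4$. Put
$$[x,y]_\rho=\{u: c(x,u)\le\rho,\ c(u,y)\le\rho\}.$$
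If an endpoint is given by an out-of-range index, its condition is omitted.

For $k<n$, the *$k$-hop cost* of a tour $v_1,\dots,v_n$, with indices extended periodically, is $\sum_{i=1}^n\sum_{\Delta=1}^k c(v_i,v_{i+\Delta})$. *Hop-ATSP* asks for a tour minimizing this cost, with $k$ part of the input. A *depot* is a vertex of probability 1. We use three facts from [CPT].

**Fact A** (Theorem 2.2 and Lemma 4.2). Let $\alpha$ be nondecreasing. A polynomial-time $\alpha(n)$-approximation for Hop-ATSP with costs in $\{0,\dots,2n^3\}$ yields a polynomial-time $O(\alpha(5n^2))$-approximation for Asymmetric A Priori TSP. The reduction is deterministic.

**Fact B** (Lemmas 4.4 and 4.5). The adaptivity gap is at most 6 times the gap for instances with a depot.

**Fact C** (Propositions 4.7 and 4.8). Suppose there is a depot, and let $P=\mathbb E\,\mathrm{TSP}(A)$. Every tour has expected cost at most $6p(V)P$. If all probabilities are at least $\pi$, then $\mathrm{TSP}(V)\le\lceil1/\pi\rceil P$.

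The next lemma turns a bound on hop cost into bounds on individual distances.

**Lemma 4.** Let $8\le k<n$, and let the tour $v_1,\dots,v_n$ have $k$-hop cost $F$. Define
$$C(v_i)=\sum_{\Delta=1}^k\big(c(v_{i-\Delta},v_i)+c(v_i,v_{i+\Delta})\big),$$
so that $\sum_vC(v)=2F$. There is an $n$-periodic sequence $\zeta_l\ge0$ with $\sum_{l=1}^n\zeta_l=O(F/k^2)$ such that, for all integers $i<j$:

(a) if $j-i\le k$, then $c(v_i,v_j)\le\dfrac{C(v_i)+C(v_j)}{j-i}$;

(b) if $j-i\ge k$, then $c(v_i,v_j)\le\dfrac{16\,(C(v_i)+C(v_j))}{k}+\displaystyle\sum_{i<l<j}\zeta_l$.

*Proof.* For (a), sum $c(v_i,v_j)\le c(v_i,v_l)+c(v_l,v_j)$ over $l=i+1,\dots,j$.

For (b), let $w=\lfloor k/8\rfloor\ge k/16$. Partition the indices periodically into windows of between $w$ and $2w$ consecutive indices. In each window choose an *anchor* $l$ minimizing $C(v_l)$, and set $\zeta_l=2C(v_l)/w$. Set $\zeta_l=0$ elsewhere. The sum over one period is at most $4F/w^2$.

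If $j-i\ge k$, the windows of $i$ and $j$ are at least two apart. Travel from $i$ to $j$ through anchors, advancing two or three windows at a time. Each step advances the index by between $w$ and $8w\le k$. Applying (a) to each step gives (b). ∎

## 3. Finding long sequences with decaying costs

Let $r(\Delta)=\kappa+\theta/\Delta$ for real $\Delta>0$, where $\kappa,\theta\ge0$. An *$r$-sequence* is a sequence of **distinct** vertices $s_1,s_2,\dots$ with $c(s_i,s_j)\le r(j-i)$ for all $i<j$.

Fix an integer $M\ge2$ and put
$$q=\lceil\log_M\log n\rceil,\qquad D=16^{q+1},\qquad \Lambda=68D^5=O\big((\log n)^{20/\log M}\big).$$

**Theorem 5.** There is a deterministic algorithm with running time $n^{O(M)}$ that, given $U\subseteq V$, $k\le n$ and $r$, has the following guarantee. If $U$ contains an $r$-sequence of length $k$, it returns a $\Lambda r$-sequence in $U$ of length at least $k/\Lambda$.

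Round $k$ down to a power of two. It then suffices to achieve length $k/(34D^4)$. If $k<D^2$, a single vertex suffices, so assume $k\ge D^2$.

### 3.1 The search space

**Scales.** Set $b_0=k$. Given $b_{h-1}\ge D^2$, define
$$w_{h,i}=16^i\,b_{h-1}/D^2,\qquad \rho_{h,i}=16^i\,r(w_{h,0})\qquad(0\le i\le q+1).$$
Choose $i_h\in\{0,\dots,q\}$ and set $b_h=8w_{h,i_h}$ and $\rho_h=\rho_{h,i_h}$. Stop at the first $H$ with $b_H<D^2$. We call these choices a *schedule*. Every $b_h$ is a power of two, and
$$2D\le b_{h-1}/b_h\le D^2/8,\qquad 4\rho_h\le D^3r(b_{h-1}).\tag{1}$$
In particular $(2D)^H\le n$. Since $q+1\le 2D$, there are at most $n$ schedules. The algorithm tries all of them.

**Cells.** The *cells of level $h$* partition the positions $1,\dots,k$ into intervals of length $b_h$. The cells form a tree with root at level 0 and *leaves* at level $H$. We write $I^\uparrow$ for the parent of $I$, and $I\pm1$ for its neighbors on the same level. A cell counts as its own ancestor.

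We will assign *pivots* $z_I\in U$ to non-root cells. They define *candidate sets* by
$$U_{\rm root}=U,\qquad U_I=U_{I^\uparrow}\cap[z_{I-1},z_{I+1}]_{4\rho_h}\quad\text{for $I$ of level }h\ge1.\tag{2}$$

**Nets.** For nonempty $Y\subseteq U$ and an integer $j\ge0$, consider the sets $Y\cap[x,y]_\rho$ with $x,y\in U$ that have size at least $2^{-j}|Y|$. Let $\mathrm{Net}_j(Y,\rho)\subseteq Y$ be their greedy hitting set, with ties broken in a fixed way. There are at most $n^2$ such sets, and each greedy step hits at least a $2^{-j}$ fraction of those remaining. Hence
$$|\mathrm{Net}_j(Y,\rho)|\le2^j\cdot2\log n.$$

**Signatures.** A *signature* of a leaf specifies data for every level $h\ge1$ and every cell $J$ of that level within two cells of the leaf's ancestor. The data are an integer *weight* $j_J\ge0$ and a pivot
$$z_J\in\mathrm{Net}_{j_J}(U_{J^\uparrow},\rho_h).$$

This is well defined from the top down. By (2), the pivots determine $U_I$ for all $I$ within one cell of the ancestor. Those cells include the parents of all cells specified on the next level.

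We require $|U_I|\ge b_h$ for every level-$h$ set so determined. We also require that the total weight be at most $W=50M\log n$.

A signature has at most $5H$ entries. There are thus at most $2^{W+5H}$ weight vectors, each with at most $2^W(2\log n)^{5H}$ choices of pivots. Since $2\log n\le 2M^q\le(2D)^{\log M}$, we have $(2\log n)^{5H}\le n^{5\log M}$. So all signatures can be enumerated from the top down in time $n^{O(M)}$.

**Chains.** Two signatures are *compatible* if both of the following hold:

- They assign the same pivot to every cell that they both specify.
- For every $h$, we have $c(z_J,z_{J'})\le4\rho_h$ whenever $J<J'$ are level-$h$ cells, each specified by at least one of the two signatures.

A *chain* is a list of signatures of strictly increasing leaves in which consecutive signatures are compatible. A longest chain is a longest path in an acyclic digraph of size $n^{O(M)}$.

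The algorithm computes a longest chain for each schedule, applies Lemma 7 below, and returns the longest resulting sequence.

### 3.2 A long chain exists

**Lemma 6.** If $U$ contains an $r$-sequence $s_1,\dots,s_k$, then some schedule has a chain containing at least half of the leaves.

*Proof.* We choose the schedule and the pivots of all cells level by level, maintaining $s_t\in U_I$ whenever $t\in I$. Let $\Phi_h$ be the average of $\log|U_I|$ over the cells of level $h$.

*Choosing the scale.* Suppose level $h-1$ is complete. For a position $t$, let $U(t)$ be the candidate set of its level-$(h-1)$ cell. For $0\le i\le q+1$ define
$$G_i(t)=U(t)\cap[s_{t-w_{h,i}},\,s_{t+w_{h,i}}]_{\rho_{h,i}},\qquad \gamma_i(t)=\log\frac{|U(t)|}{|G_i(t)|}.$$
Since $s_t\in G_i(t)$, we have $0\le\gamma_i(t)\le\log n$. Let $g_i$ be the average of $\gamma_i(t)$ over all $t$. Some $i\in\{0,\dots,q\}$ satisfies
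$$g_i\le Mg_{i+1}+1,\tag{3}$$
since otherwise $g_q>1$ and $g_0>M^q\ge\log n$. Take this $i$ as $i_h$. Abbreviate $w=w_{h,i}$, $b=b_h=8w$ and $\rho=\rho_h$. Note that $\rho\ge r(w)$.

*Choosing the pivots.* For a cell $J=(a,a+b]$, let $t_J$ minimize $\gamma_i$ over its middle half $(a+2w,a+6w]$. Set $j_J=\lceil\gamma_i(t_J)\rceil$. By the definition of a net, we may choose
$$z_J\in G_i(t_J)\cap\mathrm{Net}_{j_J}(U_{J^\uparrow},\rho).$$
The value $\gamma_i(t_J)$ is at most twice the average of $\gamma_i$ on $J$. So the average weight on this level is at most $1+2g_i$.

Routing through $s_{t_J-w}$ or $s_{t_J+w}$ gives
$$c(s_t,z_J)\le2\rho\ \text{ for }t\le a,\qquad c(z_J,s_t)\le2\rho\ \text{ for }t\ge a+b.\tag{4}$$
This has three consequences.

1. If $J<J'$, then $c(z_J,z_{J'})\le4\rho$, by routing through $s_{a+b}$.
2. If $t\in I$, then $s_t\in U_I$. The invariant is maintained, and $|U_I|\ge b$.
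3. If $t\in I$ and $u\in U_I$, then $c(s_{t-2b},u)\le6\rho$ and $c(u,s_{t+2b})\le6\rho$ whenever these indices exist. To see this, route through $z_{I-1}$ and $z_{I+1}$ respectively.

*Telescoping.* Since $2b=w_{h,i+1}$ and $6\rho\le\rho_{h,i+1}$, the third consequence gives $U_I\subseteq G_{i+1}(t)$ for all $t\in I$. Therefore $g_{i+1}\le\Phi_{h-1}-\Phi_h$. By (3), the average weight on level $h$ is at most
$$3+2M(\Phi_{h-1}-\Phi_h).$$

Once all levels are complete, give each leaf the pivots and weights of the cells that its signature must specify. The average total weight over the leaves is at most
$$5\sum_{h=1}^H\big(3+2M(\Phi_{h-1}-\Phi_h)\big)\le15H+10M\log n\le W/2.$$
By Markov's inequality, at least half of the leaves receive valid signatures. These are pairwise compatible by the first consequence. ∎

### 3.3 Extracting distinct vertices

The candidate sets of a chain may overlap heavily, so we cannot simply pick one vertex per leaf. However, an overlap between two distant cells forces the candidate sets between them to have small diameter. We can then take many vertices from one such set.

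**Lemma 7.** From a chain of length $N$ we can compute in polynomial time a $4D^5r$-sequence of length at least $N/(17D^2)$.

*Proof.* Call a cell *live* if it contains a leaf of the chain. The leaves whose signatures specify a given cell form an interval. Compatibility therefore makes the pivots globally consistent, and each live cell $I$ has a well-defined set $U_I$.

On each level, rank the live cells consecutively from left to right. The *gap* between two live cells of the same level is the difference of their ranks. Put $\tau_h=D^5r(b_{h-1})$, which is nondecreasing in $h$.

**Claim 1.** If live cells $I<J$ of level $h$ have gap at least 2, then $c(u,v)\le\tau_h$ for all $u\in U_I$ and $v\in U_J$.

If their parents have gap at least 2, this follows by induction. Otherwise, list the live cells from $I$ to $J$ as $I=I_0<\dots<I_d=J$. By (1), $2\le d<D^2/4$. Consider the walk
$$u,\ z_{I+1},\ z_{I_1},\dots,z_{I_{d-1}},\ z_{J-1},\ v.$$
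Its first and last steps cost at most $4\rho_h$ by (2). Every other step is either trivial or costs at most $4\rho_h$. The latter bound comes from compatibility between the last chain leaf in some $I_a$ and the first in $I_{a+1}$. The total is at most $(d+2)\cdot4\rho_h\le\tau_h$, proving the claim.

Call a live cell $I$ of level $h\ge1$ *tight* if it is a leaf or if $c(v,v')\le2\tau_h$ for all $v,v'\in U_I$.

**Claim 2.** If live cells $I<J$ have gap at least 4 and $U_I\cap U_J\ne\emptyset$, then each of them has gap 2 to a tight cell.

Let $u$ be a common vertex. Let $K$ lie between $I$ and $J$, with gap at least 2 to both. For $v,v'\in U_K$, Claim 1 gives $c(v,v')\le c(v,u)+c(u,v')\le2\tau_h$. So every such $K$ is tight, proving the claim.

*Selecting cells.* Call a tight cell *dominant* if none of its proper ancestors has gap at most 3 to a tight cell. Let $f_h=b_h/b_H$ be the number of leaves, live or not, in a level-$h$ cell. We call $f_h$ the *size* of the cell.

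Start at any live leaf. While the current cell is not dominant, move to a tight cell having gap at most 3 to one of its proper ancestors. The level strictly decreases, so we reach a dominant cell.

A move to level $h'$ changes the rank of the current cell's first live leaf by at most $4f_{h'}$. If we finish at level $h$, the total change is therefore at most $8f_h$. Thus at most $17f_h$ starting leaves lead to any one dominant cell of level $h$. It follows that the dominant cells have total size at least $N/17$.

Keep the dominant cells whose rank lies in one residue class modulo $D^2$. Choose the class so that the kept cells have total size at least $N/(17D^2)$.

*Distinct kept cells $K,K'$ have disjoint candidate sets.* There are two cases.

- Suppose they have the same level. Their gap is at least $D^2$, so by (1) their parents have gap at least 4. A common vertex would contradict dominance, by Claim 2 applied to the parents.
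- Suppose $K'$ is deeper, and let $J$ be its ancestor on the level of $K$. Since $K'$ is dominant and $K$ is tight, $J$ and $K$ have gap at least 4. A common vertex would contradict the dominance of $K'$, by Claim 2 applied to $J$ and $K$.

In both cases, the ancestors of $K$ and $K'$ on the shallower of their two levels have gap at least 4. In particular, the kept cells are disjoint intervals.

*The output.* Go through the kept cells from left to right. For a cell $K$ of level $h$, output any $f_h$ vertices of $U_K$. This is possible because $|U_K|\ge b_h\ge f_h$.

Suppose $u$ is output $\Delta\ge1$ places before $v$. We show that, for some $h$,
$$c(u,v)\le2\tau_h\quad\text{and}\quad\Delta\le2b_{h-1}.\tag{5}$$
If both come from the same cell, that cell is tight and is not a leaf. So (5) holds with $h$ its level.

Otherwise, let $h$ be the first level on which the ancestors of their cells have gap at least 2. Claim 1 gives $c(u,v)\le\tau_h$. On level $h-1$ the ancestors have gap at most 1. Every kept cell from that of $u$ to that of $v$ lies inside these one or two ancestors. Hence $\Delta\le2f_{h-1}$, and (5) holds.

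Finally, (5) gives $c(u,v)\le2D^5r(\Delta/2)\le4D^5r(\Delta)$. ∎

For the schedule of Lemma 6 we have $N\ge k/(2b_H)\ge k/(2D^2)$. Lemma 7 then gives length at least $k/(34D^4)$. This proves Theorem 5.

## 4. Proof of Theorem 1

We give an $O(\Lambda\log n)$-approximation for the Hop-ATSP instances of Fact A. Taking $M=2^{\lceil20/\varepsilon\rceil}$ then proves Theorem 1.

The hop cost of a tour $T$ lies between $c(T)$ and $k^2c(T)$. So for $k<8$ we use the constant-factor ATSP algorithm of [STV]. Assume $k\ge8$.

Let $\mathrm{OPT}$ be the optimal hop cost. For the analysis, apply Lemma 4 to an optimal tour. Sort the values $C(v)$ as $C_1\ge\dots\ge C_n$. Put $k'=\lceil k/\Lambda\rceil$.

### 4.1 Rings

For parameters $\kappa,\theta$, a *block* is a triple $(x,B,y)$ in which $B$ is a $\Lambda r$-sequence of exactly $k'$ vertices of $[x,y]_\kappa$. Note that $c(x,y)\le2\kappa$.

A *ring* is a cyclic list of $\ell\ge1$ blocks $(x_i,B_i,y_i)$ with common parameters. Its *length* and *price* are
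$$L=\sum_{i=1}^\ell\big(2\kappa+c(y_i,x_{i+1})\big),\qquad \text{price}=k\kappa+\theta\log n.$$
A ring is *good* if the $B_i$ are pairwise disjoint and $L\le27\kappa\ell$.

**Lemma 8.** Given $X\subseteq V$ with $m=|X|\ge6k$, we can find in time $n^{O(M)}$ a good ring with all $B_i\subseteq X$ and with price
$$O\big(\mathrm{OPT}/m+C_{\lceil m/2\rceil}\log n\big).$$

*Proof.* We describe a procedure that succeeds for
$$\theta=2C_{\lceil m/2\rceil}\le 8\,\mathrm{OPT}/m,\qquad\kappa=K_0\,\mathrm{OPT}/(km),$$
where $K_0$ is a sufficiently large absolute constant. Both $\theta$ and $\mathrm{OPT}$ are polynomially bounded integers. We can therefore try all possible values and return the good ring of lowest price found.

*Finding a short ring.* For each $(x,y)\in V^2$, run Theorem 5 on $X\cap[x,y]_\kappa$. If it returns at least $k'$ vertices, form a block from the first $k'$. We claim that these blocks contain a ring with $L\le3\kappa\ell$.

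Let $X'$ consist of the $\lceil m/2\rceil$ vertices of $X$ with smallest $C$-values. Each has $C(u)\le\theta/2$. List them in optimal tour order as $u_0,u_1,\dots$, and put $\ell_0=\lfloor|X'|/(3k)\rfloor=\Theta(m/k)$. For $0\le j<\ell_0$ define
$$a_j=u_{3kj},\qquad S_j=(u_{3kj+k},\dots,u_{3kj+2k-1}).$$
Let $a_{\ell_0}$ be $a_0$, one period later. Let $\sigma_j$ be $16\theta/k$ plus the sum of the $\zeta_l$ strictly between $a_j$ and $a_{j+1}$. Then $\sum_j\sigma_j=O(\mathrm{OPT}/k^2)$, so a large enough $K_0$ ensures
$$\sum_j\sigma_j\le\kappa\ell_0/2.$$

Lemma 4(b) gives $c(a_j,a_{j+1})\le\sigma_j$ and $S_j\subseteq[a_j,a_{j+1}]_{\sigma_j}$. Consider two vertices that are $\Delta$ places apart in $S_j$. The cost from the earlier to the later is at most $\theta/\Delta$ if Lemma 4(a) applies, and at most $\sigma_j$ otherwise.

At least $\ell_0/2$ indices have $\sigma_j\le\kappa$. For each of them, $S_j$ is an $r$-sequence in $X\cap[a_j,a_{j+1}]_\kappa$, so we found a block for $(a_j,a_{j+1})$. In order, these $\ell\ge\ell_0/2$ blocks form a ring of length at most $2\kappa\ell+\sum_j\sigma_j\le3\kappa\ell$. This proves the claim.

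A minimum mean cycle computation [K] on the blocks, with loops allowed, now finds a ring with $L\le3\kappa\ell$.

*Making the blocks disjoint.* We maintain the weaker invariant $L\le3\kappa(\ell+2)$. Suppose two distinct blocks $i,j$ that are not cyclically adjacent share a vertex. Routing through that vertex gives $c(x_i,y_j)\le2\kappa$ and $c(x_j,y_i)\le2\kappa$.

Delete both blocks, and close each of the two remaining nonempty stretches into a ring. By the triangle inequality, $L_1+L_2\le L$. Also $(\ell_1+2)+(\ell_2+2)=\ell+2$. So one of the two rings satisfies the invariant, and we continue with it.

Eventually only cyclically adjacent blocks intersect. Keep $\ell'=\max(1,\lfloor\ell/2\rfloor)\ge\ell/3$ pairwise nonadjacent blocks. Deleting a block does not increase the length, so $L\le9\kappa\ell\le27\kappa\ell'$. ∎

### 4.2 The algorithm

Start with $X=V$. While $|X|\ge6k$, apply Lemma 8 and remove the sets $B_i$ of the resulting ring from $X$. Then do the following for every $z\in V$, and return the best tour.

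1. For each ring, take the closed walk $x_1,y_1,x_2,y_2,\dots$. Associate the block $B_i$ with the arc $(x_i,y_i)$.
2. Treat each leftover $u\in X$ as a singleton block $(z,(u),z)$, associated with its own loop at $z$.
3. Let $Z$ consist of $z$ and all block endpoints $x_i,y_i$. Add a constant-factor approximate ATSP tour on $Z$ [STV].
4. The resulting multigraph is connected and Eulerian. Take an Euler tour $\mathcal E$, and concatenate the blocks in the order of their arcs on $\mathcal E$.

Every vertex $u$ lies in exactly one block, so the output is a tour. Write $x_u,y_u$ for the endpoints of the block of $u$.

### 4.3 Analysis

The hop cost of the output is at most
$$k^2c(\mathcal E)+k\sum_{u}\big(c(x_u,u)+c(u,y_u)\big)+\sum_B\ \sum_{u\text{ before }v\text{ in }B}c(u,v).\tag{6}$$
Indeed, route each hop pair $(u,v)$ not counted in the last term from $u$ to $y_u$, along $\mathcal E$ to $x_v$, and then to $v$. Fix an arc of $\mathcal E$, and consider the first block at or after it. Every pair using this arc straddles the start of that block in the output. There are at most $k^2$ such pairs.

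We bound (6) for the vertex $z$ minimizing $C(z)$.

**Rings.** Distribute among the $\ell k'$ vertices of a ring the quantity $k^2L$, together with the ring's contribution to the last two terms of (6). Each vertex receives at most
$$27\Lambda k\kappa+2k\kappa+\Lambda\sum_{\Delta=1}^kr(\Delta)=O(\Lambda)\cdot\text{price}.$$
Number the removed vertices in reverse order of removal. Vertex number $i$ was removed in an iteration with $m\ge i$. By Lemma 8, the total charge is
$$O(\Lambda)\sum_{i=1}^n\Big(\frac{\mathrm{OPT}}i+C_{\lceil i/2\rceil}\log n\Big)=O(\Lambda\log n)\,\mathrm{OPT}.\tag{7}$$

**Leftover vertices.** Applying Lemma 4(b) across at most two periods shows that, for all $u,v$,
$$c(u,v)\le16\,(C(u)+C(v))/k+O(\mathrm{OPT}/k^2).$$
There are fewer than $6k$ leftover vertices $u$, and $C(z)\le C(u)$. So they contribute $O(\mathrm{OPT})$ to the middle term of (6).

**Connecting the rings.** From the first block of each ring, independently choose a uniformly random *representative*. The blocks are disjoint, so each vertex is chosen with probability at most $\Lambda/k$. Let $R$ consist of $z$ and the representatives.

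By Markov's inequality, a Chernoff bound and a union bound, some outcome satisfies both of the following:

- $\sum_{u\in R}C(u)=O(\Lambda\,\mathrm{OPT}/k)$.
- Any $k$ consecutive positions of the optimal tour contain at most $\beta$ members of $R$, for an integer $\beta=O(\Lambda+\log n)$.

List $R$ in tour order within one period, and split it into $\beta$ classes by list index modulo $\beta$. Successive members of a class are at least $k$ positions apart. Visit class $j$ during period $2j$ of the periodically extended tour, for $j=0,\dots,\beta-1$, and return to the starting vertex in period $2\beta$. Lemma 4(b) applies to every step, so
$$\mathrm{TSP}(R)\le\frac{32}k\sum_{u\in R}C(u)+2\beta\sum_{l=1}^n\zeta_l=O\big((\Lambda+\log n)\,\mathrm{OPT}/k^2\big).$$

Each ring's closed walk can be routed through its representative at total cost at most $L$. Hence $\mathrm{TSP}(Z)\le\mathrm{TSP}(R)+\sum L$, where the sum is over all rings. With (7), this gives $k^2c(\mathcal E)=O(\Lambda\log n)\,\mathrm{OPT}$.

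All terms of (6) are thus $O(\Lambda\log n)\,\mathrm{OPT}$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Trevisan [T] proved that, for large constant $B$, Set Cover with sets of size at most $B$ is NP-hard to approximate within $\ln B-O(\ln\ln B)$. We show that an $\alpha$-approximation for our problem gives a $9\alpha$-approximation for Set Cover, for every fixed $B\ge2$. This proves the theorem.

**Construction.** Let the sets be $S_0,\dots,S_{m-1}$, with union $E$, and let the minimum cover size be $K$. Put $L=B^2$. Create a depot $d$ and, each with probability $1/L$, the vertices
$$(t,a,e)\in\{1,\dots,L\}\times\mathbb Z_m^L\times E.$$
Let $\mathbf 1_t$ denote the $t$-th unit vector. Form an acyclic digraph with arcs
$$(t,a,e)\to(t+1,\ a+i\mathbf 1_t,\ e')\qquad\text{for }t<L\text{ and }e,e'\in S_i.$$
The depot is isolated. Set $c(u,v)=0$ if $v$ is reachable from $u$, and $c(u,v)=1$ otherwise. The triangle inequality holds, and the instance has polynomial size.

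Call $\{t\}\times\{a\}\times E$ a *copy* and $\{t\}\times\{a\}\times S_i$ a *piece*. There are $Lm^L$ copies.

**From a cover to a tour.** Assign each element to one set of an optimal cover that contains it. For each $S_i$ in the cover and each $a\in\mathbb Z_m^L$, form a *lap*. For $t=1,\dots,L$, the lap visits the elements assigned to $S_i$ in the copy indexed by
$$\big(t,\ a+i(\mathbf 1_1+\dots+\mathbf 1_{t-1})\big).$$
These $Km^L$ laps partition the non-depot vertices. Concatenate them after $d$.

After shortcutting, a step inside a lap costs 1 only if both its ends have the same $t$. A lap has at most $L\binom B2/L^2\le1/2$ such active pairs in expectation. Entering a lap or the depot costs at most 1. So the expected cost is at most $1+\frac32Km^L\le3Km^L$.

**From a tour to a cover.** First observe that, for any $x,y$, the vertices on all directed $x$–$y$ paths can be covered by $L$ pieces. Indeed, let $x=(t,a,e)$ and $y=(t',a',e')$. For $t\le s<t'$, every such path leaves layer $s$ using the set with index $(a'-a)_s$. This determines one piece in each of these layers. One more piece covers $y$.

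Now let $T$ be a tour of expected cost $F$. Cut $T[A]$ at its steps of cost 1. Apart from the depot, this leaves at most $c(T[A])$ *runs*. For each run, take the at most $L$ pieces covering all paths from its first to its last vertex.

For $v\ne d$, let $v^-$ and $v^+$ be the nearest active vertices other than $v$ before and after $v$ on $T$. Put $\delta_v=c(v^-,v)+c(v,v^+)$. The chosen pieces cover every active $v\neq d$. They also cover every inactive $v$ with $\delta_v=0$, because $v$ then lies on a path between consecutive vertices of a run. Cover each remaining non-depot vertex by one more piece. In total we use at most
$$Y=L\,c(T[A])+\sum_{v\ne d}\delta_v$$
pieces.

The variable $\delta_v$ is independent of whether $v$ is active, and $\sum_{v\in A\setminus\{d\}}\delta_v\le2c(T[A])$. Hence $\sum_v\mathbb E\,\delta_v\le2LF$, and $\mathbb EY\le3LF$.

Conditional expectations of $Y$ are polynomial-size sums of explicit products of probabilities. We can therefore find deterministically a set $A$ with $Y\le3LF$. Some copy is then covered by at most $3F/m^L$ pieces, and these form a set cover. If $F\le3\alpha Km^L$, its size is at most $9\alpha K$. ∎

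## 6. Proof of Theorem 3

### 6.1 Lower bound

We use a variant of the layered example of [CPT], with different proportions. For $k\ge8$, take $k^2$ layers of $k\lceil\log k\rceil$ vertices each, so $n=k^3\lceil\log k\rceil$. All probabilities are $1/k$. Moving to a strictly later layer costs 0, and every other move between distinct vertices costs 1.

The value $\mathrm{TSP}(A)$ is at most the largest number of active vertices in a layer. By a Chernoff bound, its expectation is $O(\log k)$.

Consider any tour, with $k$-hop cost $F$. We claim that $F=\Omega(n)$. Suppose $F\le n/4$. Then at least $n/2$ vertices have $C(v)=0$. By Lemma 4, the tour shortcut to these vertices costs at most $\sum_{l=1}^n\zeta_l=O(F/k^2)$. It also costs at least $n/(2k^2)$, because a zero-cost path has at most $k^2$ vertices. The claim follows.

Each hop pair is consecutive in $T[A]$ with probability at least $k^{-2}(1-1/k)^{k-1}\ge1/(ek^2)$. Every tour therefore has expected cost $\Omega(n/k^2)=\Omega(k\log k)$. The gap is $\Omega(k)=\Omega((n/\log n)^{1/3})$. For other values of $n$, add vertices of probability zero.

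### 6.2 Upper bound

By Fact B, assume there is a depot $d$. Ignore vertices of probability zero, and let $P=\mathbb E\,\mathrm{TSP}(A)>0$. We call $p(X)=\sum_{v\in X}p(v)$ the *mass* of $X$.

**Lemma 9.** Let $X$ have mass $\mu\ge8$. Suppose every $v\in X$ has $p(v)\le1/2$ and $c(d,v)+c(v,d)\le2P$. Then there are a set $X'\subseteq X$ of mass at least $\mu/48$ and a tour on $X'\cup\{d\}$ of expected cost $O(\sqrt{\mu\log n}+\log n)\,P$.

*Proof.* **Step 1: a cheap Markov chain and a symmetric distance.** Put $\nu=p/\mu$ on $X$, and $\lambda=\mu/(128P)$. Sinkhorn's theorem [Si] says that a positive matrix can be diagonally scaled to any positive row and column sums with equal totals. So there are $a_u,b_v>0$ for which $Q(u,v)=a_ub_ve^{-\lambda c(u,v)}$ makes all of
$$\mathrm{out}_u=\big(Q(u,v)\nu_v\big)_{v\in X},\qquad \mathrm{in}_v=\big(\nu_uQ(u,v)\big)_{u\in X}$$
probability distributions. The Markov chain with transitions $\mathrm{out}$ has stationary distribution $\nu$ and time reversal $\mathrm{in}$.

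For a stationary step $(u,v)$, the quantity $\mathbb E\ln Q(u,v)$ is a relative entropy, so it is nonnegative. Also $a_ub_u=Q(u,u)\le1/\nu_u$. Therefore
$$\lambda\,\mathbb E\,c(u,v)=\sum_u\nu_u\ln(a_ub_u)-\mathbb E\ln Q(u,v)\le\sum_u\nu_u\ln(1/\nu_u)\le\ln n.$$
A stationary step thus has expected cost at most $\eta=(\ln n)/\lambda$.

Using total variation distance, define the symmetric pseudometric
$$\delta(u,u')=\mathrm{TV}(\mathrm{out}_u,\mathrm{out}_{u'})+\mathrm{TV}(\mathrm{in}_u,\mathrm{in}_{u'}).$$
The triangle inequality for $c$ gives the pointwise bounds
$$\mathrm{out}_u\ge\frac{a_u}{a_{u'}}e^{-\lambda c(u,u')}\,\mathrm{out}_{u'},\qquad \mathrm{in}_{u'}\ge\frac{b_{u'}}{b_u}e^{-\lambda c(u,u')}\,\mathrm{in}_u.$$
If distributions satisfy $f\ge e^{-x}f'$, then $\mathrm{TV}(f,f')\le1-e^{-x}\le x$. Hence
$$\delta(u,u')\le2\lambda c(u,u')+\ln(a_{u'}/b_{u'})-\ln(a_u/b_u).$$
The logarithms telescope along a closed walk. So the $\delta$-length of a closed walk is at most $2\lambda$ times its cost.

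**Step 2: groups.** For as long as possible, remove from $X$ a *group*, meaning a set of $\delta$-diameter at most $1/4$ and mass in $[1/2,1]$. Let $Y$ be the remainder. Every $\delta$-ball of radius $1/8$ in $Y$ has mass less than $1/2$, since otherwise it would contain a group.

Suppose $p(Y)>\mu/2\ge4$, and let $u\in Y$. With probability at least $p(u)/4$, the following three independent events all occur: $u$ is active, no other vertex of its ball is active, and some vertex of $Y$ outside the ball is active. In that case, the step leaving $u$ in any tour on $A\cap Y$ has $\delta$-length above $1/8$.

So a cheapest tour on $A\cap Y$ has expected $\delta$-length at least $p(Y)/32>\mu/64=2\lambda P$. This contradicts Step 1. The groups therefore have total mass at least $\mu/2$.

**Step 3: a closed walk.** Let $g=\lfloor\mu/2\rfloor$ and $\tau=\lceil\sqrt{\mu/\ln n}\,\rceil$. Run $g$ independent stationary walks of $2\tau$ steps each. We show how to join them at expected cost $O(\sqrt\mu\,P)$.

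By a *sample* we mean $g$ independent draws from $\nu$. A Poisson$(\mu)$ number of draws contains each $v$ independently with probability $1-e^{-p(v)}\le p(v)$. By Chebyshev's inequality, this number is at least $g$ with probability at least $1/2$. Hence a cheapest tour through a sample and $d$ has expected cost at most $2P$.

Given two independent samples, there is a directed perfect matching from the first to the second of expected cost $O(\sqrt g\,P)$. To see this, draw all $2g$ points and fix a cheapest tour through them, of expected cost at most $4P$. Then split the points uniformly into two halves, labeled $+1$ and $-1$. A matching can be routed forward along the tour so that each arc is used at most as many times as the range of the partial sums of the labels. By the reflection principle, the maximum partial sum is at least $j$ with probability $\binom{2g}{g+j}/\binom{2g}{g}\le e^{-j^2/(2g)}$. The minimum is symmetric, so the expected range is $O(\sqrt g)$.

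The ends of our walks form a sample, and so do their starts. Match the ends to a fresh independent sample, and match that sample to the starts. Add a tour through the starts and $d$. Treating each walk as a single arc, take an Euler tour. This is a closed walk $\mathcal W$ through $d$ that contains each of the $g$ walks contiguously, and
$$\mathbb E\,c(\mathcal W)\le2\tau g\eta+O(\sqrt\mu\,P)=O(\tau\log n+\sqrt\mu)\,P.$$

**Step 4: attaching vertices.** Put $\kappa=16\eta$ and
$$f(v)=\Pr_{x\sim\mathrm{in}_v}[c(x,v)>\kappa]+\Pr_{y\sim\mathrm{out}_v}[c(v,y)>\kappa].$$
By Markov's inequality, $\sum_{v\in X}p(v)f(v)\le\mu/8$.

Each grouped vertex $v$ independently picks a uniform time $t\in\{1,3,\dots,2\tau-1\}$. Some walk is in the group of $v$ at time $t$ with probability at least $1-e^{-g/(2\mu)}\ge1-e^{-3/16}>1/6$.

If so, take the first such walk, and let $x,u,y$ be its positions at times $t-1,t,t+1$. We *attach* $v$ to this visit if $c(x,v)\le\kappa$ and $c(v,y)\le\kappa$.

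Given all positions at time $t$, the vertices $x$ and $y$ have distributions $\mathrm{in}_u$ and $\mathrm{out}_u$. So attachment fails with conditional probability at most $f(v)+\delta(u,v)\le f(v)+1/4$. The set $X'$ of attached vertices therefore satisfies
$$\mathbb E\,p(X')\ge\frac16\Big(\frac34\cdot\frac\mu2-\frac\mu8\Big)=\frac\mu{24}.$$

Order $X'$ along $\mathcal W$ starting at $d$, breaking ties at a visit arbitrarily. If a visit has $j\ge1$ active attached vertices, replace its two steps $x,u,y$ by a path from $x$ through these vertices to $y$. Different visits at odd times use disjoint steps. All distances in $X$ are at most $4P$, so the replacement adds at most $2\kappa j+4P\binom j2$.

Two vertices share a visit only if they lie in the same group and picked the same time. Since groups have mass at most 1, the expected number of such active pairs is at most $\mu/\tau$. Averaged over the construction, the expected cost of our tour is thus at most
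$$\mathbb E\,c(\mathcal W)+2\kappa\mu+4P\mu/\tau=O(\sqrt{\mu\log n}+\log n)\,P.$$

Since $p(X')\le\mu$, we have $p(X')\ge\mu/48$ with probability at least $1/48$. The tour's expected cost exceeds 100 times the last bound with probability at most $1/100$. Some outcome therefore has both required properties. ∎

To finish, put $\pi=(n\log n)^{-1/3}\le1/2$. We build tours through $d$ for three kinds of vertices.

1. The vertices with $p(v)\ge\pi$ have a tour of cost at most $\lceil1/\pi\rceil P$, by Fact C.
2. The vertices with $p(v)<\pi$ and $c(d,v)+c(v,d)\le2P$ have mass at most $n\pi$. Apply Lemma 9 repeatedly until their remaining mass is below 8. The mass decreases geometrically, so the total expected cost is $O(\sqrt{n\pi\log n}+\log^2n)\,P$.
3. The vertices with $c(d,v)+c(v,d)>2P$ have mass at most $\ln2$. Indeed, by Markov's inequality, the probability that any of them is active is at most $1/2$. So all vertices not yet covered have total mass below 9. By Fact C, any tour through them and $d$ has expected cost $O(P)$.

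The depot is always active, so concatenating these tours at $d$ and shortcutting costs at most the sum of their costs. That sum is $O((n\log n)^{1/3})\,P$. This proves Theorem 3. ∎

## 7. What remains open

Assuming P ≠ NP, the best polynomial-time ratio is superconstant and at most $O(\log^{1+\varepsilon}n)$. Its exact order remains open. The two bounds on the adaptivity gap differ by a factor of $O(\log^{2/3}n)$.

## References

[BNPV] J. Blauth, M. Neuwohner, L. Puhlmann, J. Vygen. Improved guarantees for the a priori TSP. ISAAC 2023.

[CPT] M. Christalla, L. Puhlmann, V. Traub. Approximating Asymmetric A Priori TSP beyond the adaptivity gap. arXiv:2510.17595, 2025.

[GGLS] N. Garg, A. Gupta, S. Leonardi, P. Sankowski. Stochastic analyses for online combinatorial optimization problems. SODA 2008.

[K] R. M. Karp. A characterization of the minimum cycle mean in a digraph. *Discrete Mathematics* 23, 1978.

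[Se] P. D. Seymour. Packing directed circuits fractionally. *Combinatorica* 15, 1995.

[Si] R. Sinkhorn. Diagonal equivalence to matrices with prescribed row and column sums. *American Mathematical Monthly* 74, 1967.

[ST] D. Shmoys, K. Talwar. A constant approximation algorithm for the a priori traveling salesman problem. IPCO 2008.

[STV] O. Svensson, J. Tarnawski, L. Végh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. *Journal of the ACM* 67, 2020.

[T] L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. STOC 2001.

[V] J. Vygen. Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334, 2026.
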